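\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BN}{\mathbb N}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\CB}{\mathcal B}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fI}{\mathfrak I}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bb}{\mathbf b}
\newcommand{\bfm}{\mathbf m}
\newcommand{\by}{\mathbf y}
\newcommand{\sfs}{\mathsf s}
\newcommand{\blambda}{{\boldsymbol\lambda}}
\newcommand{\bmu}{{\boldsymbol\mu}}
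\newcommand{\bnu}{{\boldsymbol\nu}}
\newcommand{\tH}{\widetilde H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{Macdonald-Shoji polynomials and the Hilbert scheme of a root stack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a $(q,t)$-deformation of the Kostka-Shoji polynomials of
$r$-multipartitions, characterized by two triangularity conditions, and prove
that its coefficients are nonnegative integers. They are the bigraded
multiplicities in the fibers of a vector bundle over the Hilbert scheme of the
root stack $[\BC/\mu_r]\times\BC$. The same bundle gives a McKay correspondence
for a nonsymplectic action of the group $G(r,1,n)$ on $\BC^{2n}$.
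\end{abstract}
\maketitle

\section{Introduction}

Let $W$ be the complex reflection group $G(r,1,n)$. T.~Shoji~\cite{sh04} attached
a polynomial $K^-_{\blambda\bmu}(t)$ to any two irreducible representations of
$W$, that is, to any two $r$-multipartitions of $n$. For $r=1$ it is the Kostka
polynomial. For $r=2$ it computes IC-stalks on the enhanced nilpotent
cone~\cite{ah08} and the cohomology of exotic Springer
fibers~\cite{ka17},~\cite{ss14}. According to M.~Finkelberg and
A.~Ionov~\cite{fi18} and T.~Shoji~\cite{sh18}, for every $r$ it is a graded
multiplicity in the sections of a line bundle on Lusztig's convolution diagram
for the cyclic quiver.

For $r=1$ this is the specialization at $q=0$ of a larger theory. According to
M.~Haiman~\cite{ha01}, the Kostka-Macdonald polynomials $K_{\lambda\mu}(q,t)$ are
the bigraded multiplicities in the fibers of the Procesi bundle over
$\Hilb^n(\BC^2)$, and so they have nonnegative coefficients. This bundle is also
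the kernel of the McKay correspondence for the symmetric
group~\cite{bkr01},~\cite{ha02}.

We construct such a theory over the Kostka-Shoji polynomials for all $r$. The
group $W$ has to act on $\BC^n\oplus\BC^n$ by the reflection representation on the
first summand, and by {\em permutations} on the second. The role of
$\Hilb^n(\BC^2)$ is played by the Hilbert scheme $\CH$ of $[\BC/\mu_r]\times\BC$.
It is a disjoint union of smooth varieties of different dimensions, and its torus
fixed points are numbered by the multipartitions. It carries a vector bundle $\CR$
of $W$-equivariant algebras whose rank depends on the component. We prove that
$\CR$ gives a semiorthogonal decomposition of the $W$-equivariant derived category
of $\BC^{2n}$ into the derived categories of the components of $\CH$
(Theorem~\ref{mckay}). Our main result is Theorem~\ref{main}: the characters of the
fibers of $\CR$ at the fixed points are the unique solutions of a system of
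Macdonald type axioms. Their Schur coefficients $K_{\blambda\bmu}(q,t)$ thus lie in
$\BN[q,t]$, and $K_{\blambda\bmu}(0,t)=K^-_{\blambda\bmu}(t)$.

Macdonald functions for $W$ were considered before by T.~Shoji~\cite{sh03}. Positivity
is known for the wreath Macdonald polynomials~\cite{ha03},~\cite{bf14}. These are
different from ours: they come from the symplectic action of $W$, from bundles of
regular representations, and from the orders defined by cores and quotients.
The components of $\CH$ are partial flag versions of the parabolic flag Hilbert
schemes of~\cite{cgm20}; see~\cite{bo24},~\cite{bhmps25} for the related
partially symmetric and nonsymmetric Macdonald polynomials. For $n=1$
Theorem~\ref{mckay} is the decomposition of the derived category of a root
stack~\cite{iu15}. Other decompositions for symmetric powers and reflection groups
are found in~\cite{ko22},~\cite{pv19}.

Our proofs rest on Haiman's theorems: we use the Gorenstein property of the
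isospectral Hilbert scheme and the strong form of the polygraph theorem. The local
freeness of $\CR$ is deduced from them by linkage~\cite{ps74} and a depth count in the
spirit of~\cite{ho74}. The use of the intersection theorem in Section~\ref{S:mckay}
follows~\cite{bkr01}.

\section{Macdonald-Shoji polynomials}

\subsection{Columns and exponents}\label{col}
We fix $r,n\geq1$ and write $[n]=\{1,\ldots,n\}$. Let
$\bmu=(\mu^{(1)},\ldots,\mu^{(r)})$ be an $r$-multipartition of $n$. A column of the
Young diagram of $\mu^{(s)}$ is called a column of $\bmu$ of {\em color} $s$. If its
height is $h$, its {\em exponents} are the numbers
$$s-1,\ s-1+r,\ \ldots,\ s-1+(h-1)r.$$
Altogether $\bmu$ has $n$ exponents, counted with multiplicities. We denote their sum
by $a(\bmu)$. The number $\Sigma_p(\bmu)$ of exponents less than $p$ is the sum of the
first $p$ terms of the sequence
$\mu^{(1)}_1,\ldots,\mu^{(r)}_1,\mu^{(1)}_2,\ldots,\mu^{(r)}_2,\ldots$.
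As in~\cite{fi18}, we write $\blambda\geq\bmu$ if
$\Sigma_p(\blambda)\geq\Sigma_p(\bmu)$ for all $p$. Equivalently, the exponents of
$\blambda$ can be matched with those of $\bmu$ so that none exceeds its partner.

\subsection{Characters}\label{char}
Let $\Gamma$ be the group of $r$-th roots of unity, and $W=W_n=\fS_n\ltimes\Gamma^n$.
This group acts on $S=\BC[u_1,\ldots,u_n,y_1,\ldots,y_n]$: the subgroup $\fS_n$
permutes the indices, while $\Gamma^n$ rescales the $u_i$ and fixes the $y_i$. We set
$$x_i=u_i^r,\qquad S_0=S^{\Gamma^n}=\BC[x_1,y_1,\ldots,x_n,y_n],\qquad
\BC[\by]=\BC[y_1,\ldots,y_n].$$
Let $U$ and $Y$ be the linear spans of the $u_i$ and of the $y_i$. The degree in the
$u_i$ is recorded by a variable $t$, and the degree in the $y_i$ by a variable $q$.

Distribute the indices $1,\ldots,n$ among the boxes of $\blambda$. The Specht
polynomial is the following product over the columns $C$ of $\blambda$, where $s(C)$
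is the color:
$$\Delta_\blambda=\prod_C\Big(\prod_{i\in C}u_i^{s(C)-1}
\prod_{i<j\in C}(x_i-x_j)\Big).$$
Its $W$-translates span an irreducible module $L_\blambda$, and this gives all the
irreducible modules. The group $\prod_CW_{|C|}$ acts on $\Delta_\blambda$ by a linear
character $\epsilon_\blambda$. Every polynomial transforming by $\epsilon_\blambda$
is divisible by $\Delta_\blambda$.

Let $X_1,\ldots,X_r$ be infinite alphabets, and $X_0=X_r$. We identify the class of
$L_\blambda$ with the product of Schur functions
$\sfs_\blambda=\prod_s\sfs_{\lambda^{(s)}}(X_s)$, see~\cite[Chapter~I, Appendix~B]{ma95}.
Let $V$ be the $\BQ(q,t)$-span of the $\sfs_\blambda$, and let $V_{\geq\bmu}$,
$V_{\leq\bmu}$ be spanned by those with $\blambda\geq\bmu$, resp.\ $\blambda\leq\bmu$.
The tensor multiplications by $\sum_i(-q)^i\Lambda^iY$ and by
$\sum_i(-t)^i\Lambda^iU^*$ are the automorphisms $\alpha$ and $\beta$ of $V$ given on
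the power sums by
$$\alpha\colon p_k(X_s)\mapsto(1-q^k)p_k(X_s),\qquad
\beta\colon p_k(X_s)\mapsto p_k(X_s)-t^kp_k(X_{s-1}).$$

\subsection{The rings $R_\bmu$}\label{rings}
Let $\bmu$ have $k$ columns, of heights $h_j$ and colors $s_j$, $j\in[k]$. We number
them so that the integers $\ell_j=r(h_j-1)+s_j$ weakly decrease. For a map
$\pi\colon[n]\to[k]$ with $|\pi^{-1}(j)|=h_j$, let $\fj_\pi\subset S$ be the ideal
generated by
$$y_i-\pi(i)\ \ (i\in[n]),\qquad e_d(x_i:\pi(i)=j)\ \ (0<d<h_j),\qquad
\prod_{\pi(i)=j}u_i^{s_j},$$
where $j$ runs through $[k]$ and $e_d$ is the elementary symmetric polynomial.
The ring $A_\bmu=S/\bigcap_\pi\fj_\pi=\prod_\pi S/\fj_\pi$ is graded by the degree in
the $u_i$ and filtered by the degree in the $y_i$. Following the idea
of~\cite{gp92},~\cite{gh93}, we set $R_\bmu=\gr A_\bmu$. This is a bigraded
$W$-module. We denote its character by $\tH_\bmu(q,t)\in V$.

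\begin{Thm}\label{main}
For every $r$-multipartition $\bmu$ of $n$ there is a unique element
$H_\bmu=\sum_\blambda K_{\blambda\bmu}(q,t)\sfs_\blambda$ of $V$ such that
\begin{enumerate}
\item $\alpha(H_\bmu)\in V_{\geq\bmu}$;
\item $\beta(H_\bmu)\in V_{\leq\bmu}$;
\item the coefficient of $\sfs_{((n),\emptyset,\ldots,\emptyset)}$ in $H_\bmu$ is
$t^{a(\bmu)}$.
\end{enumerate}
It is given by $H_\bmu=t^{a(\bmu)}\tH_\bmu(q,t^{-1})$, and
$K_{\blambda\bmu}(q,t)\in\BN[q,t]$ for all $\blambda,\bmu$.
\end{Thm}

We call $H_\bmu$ the {\em Macdonald-Shoji polynomials}. The proof is completed in
Section~\ref{S:tri}. For $r=1$ the conditions (1)--(3) are the usual characterization
of the Kostka-Macdonald polynomials.

\subsection{Kostka-Shoji polynomials}\label{ks}
Choose a total order $\preceq$ refining $\leq$. Shoji's Hall-Littlewood functions
$P^\pm_\bmu$ are the bases of $V$, unitriangular with respect to the $\sfs_\blambda$,
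which diagonalize the kernel $\sum_\blambda\beta(\sfs_\blambda)\otimes\sfs_\blambda$,
and $\sfs_\blambda=\sum_\bmu K^-_{\blambda\bmu}(t)P^-_\bmu$~\cite{sh04}. In other
words, the polynomials $K^-_{\blambda\bmu}(t)$ are determined by the conditions
\begin{equation}\label{shoji}
\sum_\blambda K^-_{\blambda\bmu}\sfs_\blambda\in
\sfs_\bmu+\sum_{\blambda\succ\bmu}\BQ(t)\sfs_\blambda,\qquad
\beta\Big(\sum_\blambda K^-_{\blambda\bmu}\sfs_\blambda\Big)\in
\sum_{\blambda\preceq\bmu}\BQ(t)\sfs_\blambda.
\end{equation}
By the main theorem of~\cite{sh18}, they coincide with the polynomials
$K_{\blambda\bmu}(t)$ defined in~\cite[2.3]{fi18} by the Lusztig-Kato formula.

\begin{Cor}\label{spec}
We have $K_{\blambda\bmu}(0,t)=K^-_{\blambda\bmu}(t)$. Thus
$t^{a(\bmu)}K^-_{\blambda\bmu}(t^{-1})$ is the graded multiplicity of $L_\blambda$ in
the ring $R_\bmu/YR_\bmu$.
\end{Cor}

\subsection{Example}
For $r=n=2$ the polynomials $K_{\blambda\bmu}(q,t)$ are as follows (the rows are
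labeled by $\bmu$):
$$\begin{array}{c|ccccc}
&(2;\emptyset)&(1;1)&(11;\emptyset)&(\emptyset;2)&(\emptyset;11)\\ \hline
(2;\emptyset)&1&0&q&0&0\\
(1;1)&t&1&qt&0&0\\
(11;\emptyset)&t^2&t&1&0&0\\
(\emptyset;2)&t^2&t+qt&qt^2&1&q\\
(\emptyset;11)&t^4&t+t^3&t^2&t^2&1
\end{array}$$

\section{The Hilbert scheme of a root stack}

\subsection{Invariant ideals}\label{hilb}
Let $\Gamma$ act on $\BC[u,y]$ by rescaling $u$, and put $x=u^r$. We denote by
$\CH=\CH(n)$ the scheme of $\Gamma$-invariant ideals $I\subset\BC[u,y]$ with
$\dim(\BC[u,y]/I)^\Gamma=n$. Such an ideal has the form
$I=\bigoplus_{s\in[r]}u^{s-1}I_s$ for ideals
$$xI_r\subset I_1\subset I_2\subset\ldots\subset I_r\subset\BC[x,y].$$
Let $n_s$ be the colength of $I_s$, so that $n_1=n$. We put $n_{r+1}=0$ and
$m_s=n_s-n_{s+1}$. Then $\CH=\bigsqcup\CH_\bfm$ over all
$\bfm=(m_1,\ldots,m_r)\in\BN^r$ with sum $n$. The scheme $\CH_\bfm$ is closed in
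$\prod_s\Hilb^{n_s}(\BC^2)$ and projective over $\Hilb^n(\BC^2)$. It is smooth, since it
is open and closed in the fixed locus of $\Gamma$ on a Hilbert scheme of the
$(u,y)$-plane. Its monomial ideals are
$$I_\bmu=(u^{\ell_1},u^{\ell_2}y,\ldots,u^{\ell_k}y^{k-1},y^k)$$
in the notation of Section~\ref{rings}, where $\bmu$ has $m_s$ columns of color $s$ for
each $s<r$.

The {\em spectrum} of $I$ is the multiset of the $n$ eigenvalues of $y$ on
$\BC[x,y]/I_1$. Let $\CH^\circ\subset\CH$ be the open set where they are distinct,
and let $D\subset\CH$ be the closed set where they are all equal. An ideal in
$\CH^\circ_\bfm$ is the intersection of $n$ {\em pieces} $(u^s-a,y-b)$ with distinct $b$,
where $a=0$ unless $s=r$. Here $m_s$ pieces have color $s$. So $\CH^\circ_\bfm$ is
irreducible of dimension $n+m_r$.

\begin{Lem}
$\CH_\bfm$ is irreducible of dimension $n+m_r$.
\end{Lem}

\begin{proof}
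Every connected component contains a monomial ideal. By smoothness it is enough to see
that $I_\bmu$ lies in the closure of $\CH^\circ$. The ideals
\begin{equation}\label{line}
I_\bmu(\tau)=\bigcap_{j\in[k]}(u^{\ell_j},y-j\tau),\qquad\tau\neq0,
\end{equation}
tend to $I_\bmu$ as $\tau\to0$. Further, $(u^{r(h-1)+s},y-b)$ deforms to the ideal
generated by $u^s\prod_{i=1}^{h-1}(x-a_i)$ and $y-b-\varepsilon x$, whose eigenvalues are
distinct for general $a_i,\varepsilon$.
\end{proof}

\subsection{The sheaf $\CR$}
The isospectral Hilbert scheme $\mathfrak X_n$ is the reduced fiber product of
$\Hilb^n(\BC^2)$ and $\Spec S_0$ over the symmetric power of $\BC^2$. According
to~\cite[Theorem~1]{ha01}, it is Gorenstein; in particular, it is flat of degree $n!$
over $\Hilb^n(\BC^2)$. Let $Z=\Spec\CP$ be its pullback to $\CH_\bfm$ along $I\mapsto I_1$.
Then $\CP$ is a locally free quotient algebra of $\CO\otimes S_0$, and the dual bundle
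$\CP^*$ is an invertible $\CP$-module. The scheme $Z$ is flat over $\CH_\bfm$ and \'etale
over $\CH^\circ_\bfm$, hence reduced.

A point of $Z$ over $\CH^\circ_\bfm$ is an ideal with a numbering of its pieces. So the
irreducible components $Z_c$ of $Z$ are labeled by the {\em colorings}, that is, the
sequences $c\in[r]^n$ in which each $s$ occurs $m_s$ times. The part $Z^\circ_c$ of $Z_c$
over $\CH^\circ_\bfm$ consists of all sequences of points $z_i=(x_i,y_i)$ with distinct
$y_i$ such that $x_i=0$ whenever $c_i<r$. For a set $\Omega$ of colorings, let $\CP_\Omega$
be the quotient of $\CP$ by the ideal of the reduced scheme $\bigcup_{c\in\Omega}Z_c$.
For $\bb\in[r]^n$ we put $\Omega(\bb)=\{c: c_i\geq b_i\text{ for all }i\}$, and we define
\begin{equation}\label{defR}
\CR=\bigoplus_{\bb\in[r]^n}u_1^{b_1-1}\cdots u_n^{b_n-1}\,\CP_{\Omega(\bb)}.
\end{equation}
Since $x_i$ vanishes on $Z_c$ for $c_i<r$, this is a $W$-equivariant quotient algebra of
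$\CO\otimes S$. Over a point of $\CH^\circ_\bfm$, the scheme $\Spec\CR$ is the disjoint
union over all numberings of the products of the $n$ subschemes defined by the pieces.
Being a torsion free quotient of $\CO\otimes S$, the sheaf $\CR$ is determined by this
description. Its rank is $n!\prod_ss^{m_s}$. We denote its fiber at $I$ by $R_I$.

\subsection{Factorization}\label{fact}
If $I\notin D$, then $I=I'\cap I''$, where $I'\in\CH(n')$ and $I''\in\CH(n'')$ have
disjoint spectra and $n',n''<n$. Analytic neighborhoods of $I\in\CH(n)$ and of
$(I',I'')\in\CH(n')\times\CH(n'')$ are isomorphic, and there
\begin{equation}\label{ind}
\CR\simeq\Ind_{W_{n'}\times W_{n''}}^{W_n}(\CR\boxtimes\CR).
\end{equation}
Indeed, both sides are torsion free quotients of $\CO\otimes S$ (the summands on the right
have disjoint supports), and they agree over $\CH^\circ$.

\section{Local freeness of $\CR$}

\begin{Prop}\label{free}
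The sheaf $\CR$ is locally free over $\CH$ and flat over $\BC[\by]$.
\end{Prop}

We treat the flatness first; the local freeness is proved in Section~\ref{pf}.

\subsection{Recollections on polygraphs}\label{poly}
Let $z_1,\ldots,z_n,w_1,\ldots,w_l$ be points of the plane, $z_i=(x_i,y_i)$. For a map
$f\colon[l]\to[n]$ let $E_f\subset(\BC^2)^{n+l}$ be the subspace given by $w_j=z_{f(j)}$
for all $j$. Let $R(n,l)$ be the coordinate ring of the reduced union of all $E_f$. For
$p\geq0$, $0\leq j\leq n$ and $0\leq k\leq l$, let $\fI(p,j,k)\subset R(n,l)$ be the ideal
of the reduced union of the subspaces
$$E_f\cap\{x_i=0\text{ for }i\in T\},\qquad T\subset[j]\setminus f([k]),\quad|T|\geq p.$$
According to~\cite[Section~4, Theorem~5]{ha01}, the $\BC[\by]$-module $R(n,l)$ has a basis
such that every ideal $\fI(p,j,k)$ is spanned by a subset of this basis.

Let $\fa$ be obtained from these ideals by sums and intersections. Then $R(n,l)/\fa$ is
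free over $\BC[\by]$. Over the locus of distinct $y_i$ the subspaces $E_f$ are disjoint,
and on each of them $\fa$ is generated by squarefree monomials in the $x_i$. Hence a
function belongs to $\fa$ if and only if it vanishes at those points of the zero set of
$\fa$ where the $y_i$ are distinct.

For a coloring $c$ we set $\rho_c(j,s)=\#\{i\leq j: c_i\leq s\}$. We call a set $\Omega$
of colorings {\em closed} if $c\in\Omega$ and $\rho_{c'}\geq\rho_c$ imply $c'\in\Omega$.

\begin{Lem}\label{yflat}
If $\Omega$ is closed, then $\CP_\Omega$ is flat over $\BC[\by]$.
\end{Lem}

\begin{proof}
Let $\CB_s$ be the vector bundle on $\CH_\bfm$ with fiber $\BC[x,y]/I_s$, and let
$\CL=\bigotimes_s\det\CB_s$. For $d\geq1$ let $M_d$ be the image of
$$F_d:=S_0\otimes\bigotimes_{s\in[r]}(\Lambda^{n_s}\BC[x,y])^{\otimes d}
\longrightarrow\Gamma(\CH_\bfm,\CP_\Omega\otimes\CL^d).$$
The variety $\CH_\bfm$ is covered by the affine open sets on which given sets of monomials
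form bases of the $\CB_s$. The coordinate ring of such a set is generated by ratios of
Pl\"ucker coordinates. So the module of sections of $\CP_\Omega$ over it is a direct limit
of the modules $M_d$, and it suffices to prove that $M_d$ is flat.

Let $l=d(n_1+\ldots+n_r)$. We cut $[l]$ into consecutive blocks: first $d$ blocks of
{\em level} $r$ and size $n_r$, then $d$ blocks of level $r-1$ and size $n_{r-1}$, and so
on. Then $F_d$ is the space of polynomials on $(\BC^2)^{n+l}$ alternating in every block
of the $w_j$. The blocks of levels greater than $s$ fill $[k_s]$, where
$k_s=d(n_{s+1}+\ldots+n_r)$. We set
$$\fa_c=\sum_{s<r}\sum_{j\in[n]}\fI(\rho_c(j,s),j,k_s),\qquad
\fa=\bigcap_{c\in\Omega}\fa_c.$$
The ideal $\fa$ is stable under the permutations within the blocks. So the image of $F_d$
in $R(n,l)/\fa$ is an isotypic direct summand of a free $\BC[\by]$-module. We claim that
this image is $M_d$.

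Consider a point of $E_f$ with distinct $y_i$ in the zero set of $\fa_c$, $c\in\Omega$.
All of $F_d$ vanishes there unless $f$ is injective on every block, so assume that it is.
For $s<r$ put $T_s=\{i:x_i=0\}\setminus f([k_s])$. The vanishing of $\fa_c$ means that
$|T_s\cap[j]|\geq\rho_c(j,s)$ for all $j,s$. In particular $|T_s|\geq n-n_{s+1}$, and
therefore $f$ maps every block of level $s+1$ bijectively onto $[n]\setminus T_s$. The
sets $T_s$ increase, so $T_s=\{i:c'_i\leq s\}$ for a coloring $c'$. We have
$\rho_{c'}\geq\rho_c$, whence $c'\in\Omega$. Thus $z=(z_i)$ lies in $Z^\circ_{c'}$, and every
block of level $s$ lists the points of the support of $\BC[x,y]/I_s$. Conversely, any
$z\in Z^\circ_{c'}$ together with such lists lies in the zero set of $\fa_{c'}$.

An element of $F_d$ vanishes at such a point if and only if the corresponding section of
$\CL^d$ vanishes at $z$. By Section~\ref{poly}, the two quotients of $F_d$ coincide.
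\end{proof}

\subsection{Proof of Proposition~\ref{free}}\label{pf}
By $\fS_n$-symmetry we only have to consider $Q=\CP_{\Omega(\bb)}$ for weakly increasing
$\bb$. Put $j_s=\#\{i:b_i\leq s\}$. Then $\Omega(\bb)$ is given by the inequalities
$\rho_c(j_s,s)\geq m_1+\ldots+m_s$, so it is closed. Its complement $\Omega'$ becomes closed
after reversing the order of $[n]$. By Lemma~\ref{yflat}, both $Q$ and $Q'=\CP_{\Omega'}$
are flat over $\BC[\by]$.

We prove that $Q$ is locally free by induction on $n$. If $n=1$ or $m_r=n$, there is just
one coloring, and $Q$ is $\CP$ or $0$. So let $n\geq2$ and $m_r<n$. Suppose that the locus
where $Q$ is not free has an irreducible component $N$, of codimension $e$.
By~\eqref{ind} and induction, $N\subset D$. We localize at the generic point of $N$, and
denote the local ring by $\CO$. Neither $Q$ nor $Q'$ is zero. The symmetric polynomials
$\sum_i(y_i-\bar y)^p$, $2\leq p\leq n$, where $\bar y$ is the mean of the $y_i$, vanish
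on $D$ and form a regular sequence in $\BC[\by]$. By flatness,
$$\depth Q\geq n-1,\qquad\depth Q'\geq n-1.$$
Let $i\geq1$ be the least integer with $\Ext^i_\CO(Q,\CO)\neq0$. This module has finite
length. The Auslander-Buchsbaum formula gives $i\leq e-n+1$.

We have $\CP^*\simeq\CP$ as a $\CP$-module. The submodule $Q^*\subset\CP^*$ is the
annihilator of the kernel of $\CP\to Q$. As $\CP$ is reduced, this annihilator is the ideal
of the remaining components, so $\CP^*/Q^*\simeq Q'$. Dualizing a free resolution
$\ldots\to G_2\to G_1\to\CP\to Q$ we obtain an exact sequence
$$0\to Q'\to G_1^*\to\ldots\to G_i^*\to C\to0,$$
in which $C$ contains $\Ext^i_\CO(Q,\CO)$. Hence $\depth C=0$ and $\depth Q'=i$. It follows
that $n-1\leq i\leq e-n+1$, that is, $e\geq2n-2$.

On the other hand, $N$ is stable under the translations of $y$, so $e\leq n+m_r-1$. This
leaves only the case $m_r=n-1$, $\dim N=1$. Then $\CH_\bfm$ is the variety of pairs of
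ideals $I'\subset I''\subset\BC[x,y]$ of colengths $n$ and $n-1$ with $I''/I'$ supported
on the line $x=0$. So $\CH_\bfm=\BA^1\times\CH_0$, where $\CH_0$ consists of the pairs with
$I''/I'$ supported at the origin, and $N=\BA^1\times\{(I',I'')\}$. The connected group $GL_2$
acts on $\CH_0$ and on $Z|_{\CH_0}$, preserving the components. Hence it fixes the point
$(I',I'')$, and both ideals are powers of $(x,y)$. Their colengths cannot be $n$ and $n-1$
for $n\geq2$. This contradiction completes the proof. \qed

\medskip

Since $\CO_\CH$ is a direct summand of $\CR$, the spectrum map $\CH\to\BC^n/\fS_n$ is flat.
In particular, $D$ has codimension at least $n-1$.

\section{The fibers of $\CR$}

\subsection{Invariants}
Let $W_{n-1}\subset W$ act on the first $n-1$ indices. The ring $S^{W_{n-1}}$ is generated by
$u_n,y_n$ and $S^W=S_0^{\fS_n}$, and the latter ring acts on $\CR$ through $\CO_\CH$. So
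$\CR^{W_{n-1}}$ is a locally free quotient of $\CO_\CH[u_n,y_n]$. It agrees with the universal
quotient over $\CH^\circ$, hence everywhere. Thus
\begin{equation}\label{inv}
R_I^W=\BC,\qquad R_I^{W_{n-1}}=\BC[u,y]/I,
\end{equation}
and the same holds in families.

\begin{Lem}\label{onecol}
Let $I=(u^{r(n-1)+s},y)$, $s\in[r]$, be the ideal of a single column $\bmu$. Then
$$R_I=\BC[u_1,\ldots,u_n]/\big(e_1(x),\ldots,e_{n-1}(x),(u_1\cdots u_n)^s\big).$$
The socle of this ring is spanned by $\Delta_\bmu$. Any monomial which is nonzero in $R_I$
divides a monomial of $\Delta_\bmu$.
\end{Lem}

\begin{proof}
The ring $R_I$ is graded. By~\eqref{inv}, the $y_i$ and all invariants of positive degree
vanish in it. So does $(u_1\cdots u_n)^s$: it is invariant if $s=r$, and
$\Omega(s+1,\ldots,s+1)=\emptyset$ if $s<r$. Hence $R_I$ is a quotient of the displayed
complete intersection. Both have dimension $n!\,s\,r^{n-1}$.

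The socle is spanned by the Jacobian of the equations. It has degree $a(\bmu)$ and transforms
by $\epsilon_\bmu$, so it is proportional to $\Delta_\bmu$. A nonzero monomial divides a
monomial spanning the socle. The exponents of the latter are congruent to $s-1$ modulo $r$,
and they are distinct because the socle is alternating. As their sum is $a(\bmu)$, they are
the exponents of $\bmu$.
\end{proof}

\begin{Cor}\label{fiber}
The fiber of $\CR$ at $I_\bmu$ is $R_\bmu$.
\end{Cor}

\begin{proof}
By~\eqref{ind} and Lemma~\ref{onecol}, the fiber at $I_\bmu(1)$ is $A_\bmu$. The
family~\eqref{line} is obtained from $I_\bmu(1)$ by rescaling $y$. By Proposition~\ref{free},
the fiber at $I_\bmu$ is the flat limit of the rescaled rings, which is $\gr A_\bmu$.
\end{proof}

\begin{Lem}\label{ytri}
If $L_\blambda$ occurs in the homology of the Koszul complex $R_\bmu\otimes\Lambda^\bullet Y$,
then $\blambda\geq\bmu$. The module $L_\bmu$ occurs in $R_\bmu/YR_\bmu$ exactly once, in degree
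$a(\bmu)$. The ring $R_\bmu$ vanishes in $u$-degrees greater than $a(\bmu)$.
\end{Lem}

\begin{proof}
The last claim holds for $A_\bmu$ by Lemma~\ref{onecol}, and so for $R_\bmu$. The ring
$R_\bmu/YR_\bmu$ is the image of $\BC[u_1,\ldots,u_n]$ in $A_\bmu$. If it contains $L_\blambda$,
it contains a nonzero vector transforming by $\epsilon_\blambda$, so $\Delta_\blambda\neq0$ in
$A_\bmu$. Then some monomial of $\Delta_\blambda$ is nonzero in some $S/\fj_\pi$. The latter
ring is a tensor product over the columns of $\bmu$. Applying Lemma~\ref{onecol} to each
factor, we match the exponents of $\blambda$ with weakly larger exponents of $\bmu$. So
$\blambda\geq\bmu$.

The polynomial $\Delta_\bmu$ is nonzero in $S/\fj_\pi$ if the fibers of $\pi$ are its own
columns. Its multiples of higher degree vanish in $A_\bmu$. This proves the second claim.

Finally, by Proposition~\ref{free} the complex $\CR\otimes\Lambda^\bullet Y$ is a locally free
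resolution of $\CR/Y\CR$. For $\blambda\not\geq\bmu$ the $L_\blambda$-isotypic part of this sheaf
vanishes near $I_\bmu$ by Nakayama's lemma. So the $L_\blambda$-isotypic part of the resolution
is split exact there, and its fiber at $I_\bmu$ is exact.
\end{proof}

\section{McKay correspondence}\label{S:mckay}

Let $D^b_W(\BC^{2n})$ be the bounded derived category of finitely generated
$S\rtimes W$-modules. The scheme $\Spec\CR$ is finite over $\CH$ and proper over $\Spec S$. So
the functors
$$\Phi_\bfm\colon D^b\operatorname{Coh}(\CH_\bfm)\to D^b_W(\BC^{2n}),\qquad
\mathcal F\mapsto R\Gamma(\CH_\bfm,\mathcal F\otimes\CR)$$
are well defined, and they have left and right adjoints by Grothendieck duality. They take
the skyscraper sheaf $\BC_I$ to $R_I$.

\begin{Thm}\label{mckay}
The functors $\Phi_\bfm$ are fully faithful. There are no nonzero morphisms from the image of
$\Phi_\bfm$ to the image of $\Phi_{\bfm'}$ unless $n_s\geq n'_s$ for all $s$. The images form a
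semiorthogonal decomposition of $D^b_W(\BC^{2n})$.
\end{Thm}

We deduce the theorem in Section~\ref{pm} from a computation of Ext groups between the
fibers of $\CR$.

\subsection{The Koszul complex}\label{kos}
For finite dimensional $S\rtimes W$-modules, $\Ext^\bullet(M,M')$ is the cohomology of the
complex $\Hom_W(M\otimes\Lambda^\bullet(U\oplus Y),M')$, whose differential is the difference of
the Koszul differentials of $M'$ and $M$. This gives a complex $\CK$ of vector bundles on
$\CH\times\CH$, in degrees $0,\ldots,2n$, whose fiber at $(I,J)$ computes $\Ext^\bullet(R_I,R_J)$.

We will use the intersection theorem in the following form, see~\cite[Section~5]{bkr01}. If
the cohomology of all the fibers of a perfect complex lies in degrees $p,\ldots,p+d$, then
every irreducible component of its support has codimension at most $d$.

\begin{Lem}\label{ends}
If $\Hom(R_I,R_J)\neq0$, then $I\subset J$. If $\Ext^{2n}(R_I,R_J)\neq0$, then $I\subset J$ and
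$I\in\CH_{(0,\ldots,0,n)}$.
\end{Lem}

\begin{proof}
By~\eqref{inv}, a nonzero morphism $R_I\to R_J$ takes $1$ to a nonzero scalar. Passing to
$W_{n-1}$-invariants we get $I\subset J$.

The space $\Ext^{2n}(R_I,R_J)$ is dual to $\Hom(R_J,R_I\otimes\Lambda^{2n}(U\oplus Y))$, and $W$
acts on $\Lambda^{2n}(U\oplus Y)$ as on $u_1\cdots u_n$. So a nonzero morphism takes $1$ to a
nonzero multiple of $v=(u_1\cdots u_n)^{r-1}\in R_I$. By~\eqref{defR}, $v=0$ unless $m_r=n$.
If $m_r=n$, then $I$ is generated by $I_1$, and $S_0v$ is isomorphic to the fiber of $\CP$ at $I$.
For $g\in J_1$ we get $g(x_n,y_n)v=0$, that is, $g\in I_1$. Hence $J_1=I_1$ and $I\subset J$.
\end{proof}

\begin{Prop}\label{ext}
\textup{(a)} If $I\not\subset J$, then $\Ext^\bullet(R_I,R_J)=0$.

\textup{(b)} For $I,J\in\CH_\bfm$ the map $\Ext^\bullet(\BC_I,\BC_J)\to\Ext^\bullet(R_I,R_J)$
induced by $\Phi_\bfm$ is bijective.
\end{Prop}

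\begin{proof}
We argue by induction on $n$. If the spectra of $I$ and $J$ differ, then a symmetric polynomial
in the $y_i$ acts on $R_I$ and $R_J$ by different scalars, and $\Ext^\bullet(R_I,R_J)=0$. If the
spectra coincide and $I\notin D$, then~\eqref{ind} gives
\begin{equation}\label{kun}
\Ext^\bullet(R_I,R_J)=\Ext^\bullet(R_{I'},R_{J'})\otimes\Ext^\bullet(R_{I''},R_{J''}).
\end{equation}

(a) We restrict $\CK$ to the open set $\{I\not\subset J\}$. By induction it is supported where all
the $2n$ eigenvalues of $I$ and $J$ are equal. This locus has codimension at least $2n-1$, since
the spectrum map is flat. By Lemma~\ref{ends}, the cohomology of the fibers lies in degrees
$1,\ldots,2n-1$. By the intersection theorem the support is empty.

(b) Apply $\Phi_\bfm$ to the two universal families of skyscraper sheaves over
$\CH_\bfm\times\CH_\bfm$. We obtain a morphism of perfect complexes $\CK_0\to\CK$ whose fiber at
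$(I,J)$ is $R\Hom(\BC_I,\BC_J)\to R\Hom(R_I,R_J)$. Let $\mathcal C$ be its cone. By~(a) it is
supported on the diagonal. By~\eqref{kun} and induction it is supported on the diagonal copy of
$D$, which has codimension at least $\dim\CH_\bfm+n-1=2n-1+m_r$.

For $I=J$ our map is bijective in degree $0$ by~\eqref{inv}. It is injective in degree $1$.
Indeed, suppose that the self-extension of $R_I$ defined by a tangent vector splits. Taking
$W_{n-1}$-invariants we see that $I$ annihilates the first order deformation of $\BC[u,y]/I$, so
the tangent vector is zero. Hence the cohomology of the fibers of $\mathcal C$ lies in degrees
$1,\ldots,2n$. If $m_r=0$, it lies in degrees $1,\ldots,2n-1$ by Lemma~\ref{ends}. Both for $m_r>0$
and for $m_r=0$ the intersection theorem gives $\mathcal C=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{mckay}}\label{pm}
The skyscraper sheaves form a spanning class in $D^b\operatorname{Coh}(\CH_\bfm)$. An exact functor
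with both adjoints is fully faithful if it is bijective on Ext groups between the objects of a
spanning class~\cite[Theorem~2.3]{br99}. So Proposition~\ref{ext}(b) gives the first claim.

If $n_s<n'_s$ for some $s$, then $\Ext^\bullet(R_I,R_J)=0$ for all $I\in\CH_\bfm$, $J\in\CH_{\bfm'}$ by
Proposition~\ref{ext}(a). So the right adjoint of $\Phi_\bfm$ kills all these $R_J$. Therefore the left
adjoint of $\Phi_{\bfm'}$ kills the image of $\Phi_\bfm$. This is the second claim.

It remains to show that the common right orthogonal of the images is zero. Suppose it is not. Then
the projection $M$ of the generator $S\rtimes W$ to this orthogonal is nonzero. All our functors and
their adjoints are equivariant for the rescalings of $u$ and $y$, so $M$ is bigraded. We tensor $M$
with the Koszul complex on a finite set of bihomogeneous generators of $S^W$ of positive degrees.
These are central, so we stay in the orthogonal. Thus we may assume that $M$ is a bounded complex of
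finite dimensional bigraded modules, with nonzero cohomology.

The Koszul complex $B=M\otimes\Lambda^\bullet U^*$ has nonzero cohomology, since the $u_i$ act
nilpotently. Choose a maximal $\bnu$ such that $L_\bnu$ occurs in $H(B)$, and put
$A=R_\bnu\otimes\Lambda^\bullet Y$. By Section~\ref{kos}, $\Ext^\bullet(R_\bnu,M)$ is the cohomology of
$\Hom_W(A,B)$ with a differential $d_0+d_1$. Here $d_0$ is induced by the differentials of $A$ and
$B$, while $d_1$ comes from the action of $U$ on $R_\bnu$ and of $Y$ on $M$. We grade $A$ and $B$ by the
$y$-degree minus the $u$-degree. Then $d_0$ preserves $\Hom_W(A_i,B_j)$, and $d_1$ maps it to
$\Hom_W(A_{i+1},B_{j+1})$.

The resulting spectral sequence has first page $\Hom_W(H(A),H(B))$. By Lemma~\ref{ytri} and the choice
of $\bnu$, only the $L_\bnu$-isotypic parts of $H(A)$ and $H(B)$ contribute, and both are nonzero. The
largest value of $j-i$ on this page is therefore attained for exactly one pair $(i,j)$. All further
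differentials preserve $j-i$ and increase $i$, so this term survives. Hence
$\Ext^\bullet(R_\bnu,M)\neq0$, a contradiction. \qed

\section{Triangularity and positivity}\label{S:tri}

\subsection{Proof of Theorem~\ref{main}}
We define $H_\bmu=t^{a(\bmu)}\tH_\bmu(q,t^{-1})$. Its Schur coefficients lie in $\BN[q,t]$ by the last
claim of Lemma~\ref{ytri}. Condition~(3) follows from~\eqref{inv} and Corollary~\ref{fiber}. The element
$\alpha(\tH_\bmu)$ is the Euler characteristic of $R_\bmu\otimes\Lambda^\bullet Y$, so~(1) follows from
Lemma~\ref{ytri}. By the same lemma, the coefficient of $\sfs_\bmu$ in $\alpha(\tH_\bmu)$ equals
$t^{a(\bmu)}$ at $q=0$. Hence the elements $\alpha(\tH_\bnu)$, $\bnu\geq\blambda$, form a basis of
$V_{\geq\blambda}$.

Let $\langle\,,\rangle$ be the pairing on $V$ for which the $\sfs_\blambda$ are orthonormal, which is
linear in the second argument and inverts $q,t$ in the first. Let $\bar\beta$ be $\beta$ with $t$
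replaced by $t^{-1}$. By Section~\ref{kos}, the bigraded Euler characteristic of
$\Ext^\bullet(R_\bnu,R_\bmu)$ is
$$\langle\alpha(\tH_\bnu),\bar\beta(\tH_\bmu)\rangle.$$
By Proposition~\ref{ext}(a), it vanishes unless $I_\bnu\subset I_\bmu$. In that case the two ideals have
the same invariant part, so the corresponding columns of $\bmu$ and $\bnu$ have equal heights, and the
color in $\bmu$ does not exceed the color in $\bnu$. Thus $\bnu\leq\bmu$ by Section~\ref{col}.

Now let $\blambda\not\leq\bmu$. Then $\bnu\not\leq\bmu$ for all $\bnu\geq\blambda$. Hence $\bar\beta(\tH_\bmu)$
is orthogonal to $V_{\geq\blambda}$, and in particular to $\sfs_\blambda$. This proves~(2).

Finally, the $H_\bnu$ are linearly independent. So those with $\bnu\geq\bmu$ form a basis of
$\alpha^{-1}(V_{\geq\bmu})$, and those with $\bnu\leq\bmu$ form a basis of $\beta^{-1}(V_{\leq\bmu})$. The
intersection of these spaces is spanned by $H_\bmu$, and~(3) fixes the scalar. \qed

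\subsection{Proof of Corollary~\ref{spec}}
The element $\tH_\bmu(0,t)$ is the character of $R_\bmu/YR_\bmu$. By Lemma~\ref{ytri},
$H_\bmu|_{q=0}$ is $\sfs_\bmu$ plus a combination of $\sfs_\blambda$ with $\blambda>\bmu$. Together with
condition~(2) at $q=0$, this shows that $H_\bmu|_{q=0}$ satisfies~\eqref{shoji} for any choice of the
total order. \qed

\end{document}
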